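\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\St}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\vr}{\varrho}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\avg}{{-}\mkern-19mu\int}

\title{Global Existence and Partial Regularity of Large Solutions to the
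Compressible Navier--Stokes Equations with Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a partial regularity theorem for the isentropic compressible
Navier--Stokes equations with constant viscosities, for $\ga>3/2$ in two
dimensions and $\ga>3$ in three. For smooth initial data of finite mass and
energy, with no restriction on their size or on vacuum, there is a global
Lions--Feireisl weak solution which is a $C^\infty$ classical solution on an
open set of space-time that contains all of the mass at every time. Almost every
fluid particle has a smooth trajectory which stays in this set forever. The same
holds for every weak solution satisfying a local energy inequality. The main
tool is an $\ve$-regularity theorem in thin material tubes of fixed duration, in
which the solution is compared with affine motions. No pointwise bound on the
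density is assumed at positive times.
\end{abstract}

Keywords: compressible Navier--Stokes equations; partial regularity; large data;
weak solutions; vacuum.

\section{Introduction}

The density $\rho\ge0$ and the velocity $u$ of a viscous isentropic gas in
$N=2$ or $3$ dimensions satisfy
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P=\dv\St(\na u),
\end{cases}
\end{equation}
where $(\na u)_{ij}=\partial_ju_i$ and
\[
P=\rho^\ga,\qquad \St(G)=\mu G+(\mu+\lambda)(\tr G)I,\qquad
\mu>0,\quad 2\mu+N\lambda\ge0 .
\]
In particular $\St(G):G\ge\mu|G|^2$. The domain $\Omega$ is $\R^N$ with vacuum
at infinity, the torus $\mathbb T^N$, or a smooth bounded domain with $u=0$ on
$\partial\Omega$. We prescribe
\begin{equation}\label{data}
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),\qquad
0\le\rho_0\in L^1\cap L^\ga,\quad \rho_0\not\equiv0,\quad \sqrt{\rho_0}\,u_0\in L^2 .
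\end{equation}

The global theories of regular solutions of \eqref{ns} rest on a small
parameter. Matsumura--Nishida \cite{MN} treated small smooth perturbations of a
constant state, and Hoff \cite{H95} allowed discontinuous data. Classical
solutions with small energy, large oscillations and vacuum were constructed by
Huang--Li--Xin \cite{HLX} in three dimensions and by Li--Xin \cite{LX} in the
plane; see Xu--Zhong \cite{XZ} for scaling-invariant conditions. Large planar
flows can be handled if the bulk viscosity is large \cite{DM}, or if it grows
with the density \cite{VK}; linear growth was reached recently in
\cite{FHL,LLY}. In three dimensions, smooth solutions can implode for certain
$\ga$ \cite{MRRS,BCG}.

For general data one has the global weak solutions of Lions \cite{L} and
Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP,F}. They agree with a sufficiently
regular solution for as long as the latter exists \cite{G,FJN}, and there are
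regularity and uniqueness results conditional on a bounded density
\cite{De,SWZ,PV}. Li and Xin \cite{LX} point to the structure and regularity of
these weak solutions as the basic open question, and their theorem answers it in
the plane when the energy is small. For incompressible flows, the answer for
large data is the partial regularity theory of Scheffer \cite{S} and
Caffarelli--Kohn--Nirenberg \cite{CKN}. From it, Robinson--Sadowski \cite{RS}
deduced that almost every particle avoids the singular set. We know of no earlier
result which gives smoothness of a general large weak solution of \eqref{ns}
anywhere after the life span of the strong solution.

Three things stand in the way. The density is not known to be bounded from above
or below, so the momentum equation is not uniformly parabolic. The density is not
smoothed by the evolution \cite{H02}, so no hypothesis in a small parabolic
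cylinder can imply smoothness unless it already contains it. Finally, the
velocity is not known to be compact in vacuum, so the local energy inequality
does not pass directly to weak limits. In this paper we deal with all three,
under the assumption
\begin{equation}\label{gam}
\ga>3/2\ \text{ if }N=2,\qquad \ga>3\ \text{ if }N=3 .
\end{equation}

We fix some notation. $B_r(x)$ is the open ball, $B_r=B_r(0)$,
$Q_r=B_r\times(0,T)$, and a barred integral is a mean value. We write
$L^p_tL^s$, $L^p_tH^s$ for Bochner spaces on $(0,T)$, and $\sup_t$ for the
essential supremum. A dot denotes the derivative of a function of $t$ alone. For
a continuous curve $Y$ on $[0,T]$ let
\[
\TT_r(Y)=\{(x,t):|x-Y(t)|<r,\ 0\le t<T\}.
\]
The energy density is $E=\frac12\rho|u|^2+H(\rho)$ with
$H(\rho)=\rho^\ga/(\ga-1)$, and $E_0$ is its initial value. If $\Omega$ is a
bounded domain, $\rho$ and $u$ are extended by zero. On the torus we use local
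coordinates, and all radii are small.

\begin{definition}\label{def}
A pair $(\rho,u)$ is a \emph{suitable weak solution} of
\eqref{ns}--\eqref{data} if the following hold for every $T<\infty$.

(i) $0\le\rho\in C([0,T];L^1)\cap L^\infty_tL^\ga$,
$\sqrt\rho\,u\in L^\infty_tL^2$ and $\na u\in L^2_tL^2$. On bounded sets,
$\rho\in L^{4\ga/3}_tL^{4\ga/3}$ and $u\in L^2_tH^1$.

(ii) \eqref{ns}--\eqref{data} hold in the sense of distributions on
$\Omega\times[0,\infty)$. The continuity equation also holds across
$\partial\Omega$.

(iii) There are Radon measures $\D\ge0$ and $\Q$ on $\Omega\times[0,\infty)$,
the second vector valued, with $\D(\Omega\times[0,T])<\infty$, such that for
$0\le\varphi\in C_c^1(\Omega\times[0,\infty))$
\begin{equation}\label{lei}
\begin{aligned}
&\iint\St(\na u):\na(\varphi u)\,dxdt+\int\varphi\,d\D+\int\na\varphi\cdot d\Q\\
&\qquad\le\int E_0\,\varphi(\cdot,0)\,dx+\iint\big(E\varphi_t+(E+P)u\cdot\na\varphi\big)\,dxdt .
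\end{aligned}
\end{equation}

(iv) There is a constant $C_*$ with the following property. Let $Y$ be a
continuous curve with $\overline{B_{2r}(Y(t))}\subset\Omega$, and let
$0\le\alpha\le1/2$. If for some $c>0$ one has
$|\{\rho(\cdot,t)<c\}\cap B_r(Y(t))|\le\alpha|B_r|$ for a.e.\ $t<T$, then
\begin{equation}\label{Q}
|\Q|(\TT_r(Y))\le C_*\,r\,\alpha^{1/3}\,\D(\TT_{2r}(Y)).
\end{equation}
\end{definition}

For $\D=0$ and $\Q=0$, condition (iv) is empty and \eqref{lei} is the usual local
energy inequality. The two measures record a possible loss of compactness of the
velocity. By (iv), the flux $\Q$ vanishes wherever the density is locally bounded
away from zero.

The \emph{regular set} $\OO$ consists of the points of $\Omega\times[0,\infty)$
having a relative neighborhood in which $(\rho,u)$ is $C^\infty$, after
modification on a null set, and $\rho>0$. It is relatively open, and $(\rho,u)$
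is a classical solution there. Its section at time $t$ is denoted by $\OO_t$.
Our main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{gam}. For all data \eqref{data} there is a global suitable weak
solution, which also satisfies
\begin{equation}\label{gei}
\int E(x,t)\,dx+\int_0^t\!\!\int\St(\na u):\na u\,dxds\le\int E_0\,dx
\qquad\text{for a.e. }t>0 .
\end{equation}
Let $\Omega_0\subset\Omega$ be an open set on which $\rho_0,u_0$ are $C^\infty$
and $\rho_0>0$. Then every suitable weak solution has the following properties.

{\rm(a)} For each $T<\infty$ there is a relatively closed set
$S_T\subset\Omega_0$ of Lebesgue measure zero such that the problem
\[
\partial_tX(y,t)=u(X(y,t),t),\qquad X(y,0)=y,
\]
has a solution with $(X(y,t),t)\in\OO$ for all $y\in\Omega_0\setminus S_T$ and
$0\le t\le T$. The map $X$ is $C^\infty$, each $X(\cdot,t)$ is a diffeomorphism
onto its image, and $\rho(X,t)\det\na X=\rho_0$.

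{\rm(b)} If $\rho_0=0$ a.e.\ outside $\Omega_0$, then
\begin{equation}\label{mass}
\int_{\Omega\setminus\OO_t}\rho(x,t)\,dx=0\qquad\text{for every }t\ge0 .
\end{equation}
\end{theorem}

\begin{remark}
Part (b) applies to all smooth data of finite mass and energy, with
$\Omega_0=\{\rho_0>0\}$. No smallness, symmetry or compatibility condition is
required, and $\rho_0$ may have compact support. Space-time then splits into
three parts. The first is $\OO$. The second is an open vacuum region, in which
$\dv\St(\na u)=0$, so that $u$ is analytic in $x$. The third is
$\partial\OO$, which is closed, nowhere dense, and without mass at any time.
Whenever $\rho(\cdot,t)>0$ a.e., the set $\Omega\setminus\OO_t$ has Lebesgue
measure zero.
\end{remark}

\begin{remark}
Letting $T\to\infty$ through the integers, we see that almost every particle in
$\Omega_0$ has a unique, smooth, global trajectory. Along it there is neither
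implosion, nor cavitation, nor any loss of derivatives. This is true however
rough the data are outside $\Omega_0$.
\end{remark}

The regularity statements follow from a criterion for a single particle.

\begin{theorem}\label{th2}
Assume \eqref{gam}. Let $(\rho,u)$ be a suitable weak solution and let $\Omega_0$
be as above. Let $Y\in H^1(0,T)$ be a curve in $\Omega$ with
$Y(0)\in\Omega_0$, let $A_0\in L^2(0,T;\R^{N\times N})$, and put
$\rho_Y(t)=\rho_0(Y(0))\exp(-\int_0^t\tr A_0)$. Suppose that, along some
sequence $r\to0$, the numbers $r^{-N}\D(\TT_r(Y))$ are bounded and
\begin{equation}\label{leb}
\int_0^T\!\avg_{B_r(Y(t))}\Big(|\na u-A_0|^2
+\frac{|u-\dot Y-A_0(x-Y)|^2}{r^2}+|\rho-\rho_Y|^{4\ga/3}\Big)dxdt\to0 .
\end{equation}
Then $(Y(t),t)\in\OO$ and $\dot Y(t)=u(Y(t),t)$ for $0\le t<T$.
\end{theorem}

\begin{remark}
In two dimensions, \eqref{gam} is the range of Lions' existence theorem without
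its endpoint. It gives $\rho\in L^2_{\rm loc}$, which keeps the density finite
along almost every trajectory. In three dimensions, $\ga>3$ is used to control
the energy flux $(E+P)u$. We do not treat smaller exponents. We also do not bound
the Hausdorff dimension of $S_T$, or exclude that a vacuum opens at an
exceptional particle.
\end{remark}

Let us describe the proof. The smoothness of the density can only come from the
initial data. We therefore replace parabolic cylinders by tubes whose radius $r$
tends to zero while their duration $T$ stays fixed. At a typical particle, the
limit of the flow under this blow-up is an affine motion whose gradient is only
$L^2$ in time. We measure the distance to such motions by an excess, which also
penalizes their acceleration on the viscous time scale $r^2$. In the tube the
inertial terms carry the factor $r^2$, while the pressure acts on the slow time
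scale as a memory term. The resulting linear system has interior estimates
uniform in $r$ (Lemma \ref{lin}). Together with a local relative energy
inequality and a local pressure estimate, they make a small excess decay
geometrically (Proposition \ref{decay}). This produces a $C^{1,1/4}$ flow map
directly, and the two-sided bound on the density is a consequence. Smoothness
then follows in Lagrangian coordinates. To find enough curves satisfying
\eqref{leb}, we apply the superposition principle to the graph of $\log\rho$.

Several ingredients are borrowed. Excess decay is the classical method of partial
regularity; see \cite{E,Lin}. Cylinders which follow the flow were used for
incompressible fluids by Vasseur \cite{V}, and integration of local averages of
$\na u$ along trajectories is the basis of Crippa--De Lellis \cite{CD}. The
relative energy is that of \cite{G,FJN}, and the pressure estimate is a local
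form of one in \cite{L}. Defect measures in the local energy inequality were used
by Wu \cite{W} for incompressible flows in four dimensions.

Section \ref{s2} collects known facts. Section \ref{s3} proves the decay of the
excess, and Section \ref{s4} derives smoothness from it. The theorems are proved
in Section \ref{s5}.

\section{Preliminaries}\label{s2}

We start with the renormalization lemma of DiPerna and Lions \cite{DL,L}.

\begin{lemma}\label{ren}
Let $0\le\rho\in L^2_tL^2_{\rm loc}$ and $u\in L^2_tH^1_{\rm loc}$ solve the
continuity equation with initial value $\rho_0$. If $b\in C^1$ and $b'$ has
compact support, then
\[
b(\rho)_t+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0,\qquad b(\rho)|_{t=0}=b(\rho_0).
\]
\end{lemma}

By truncation, the lemma extends to the unbounded functions $b$ used below, since
for these $b(\rho)$ and $\rho b'(\rho)$ are locally square integrable. Next we
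recall the superposition principle \cite[Theorem 3.4]{AC}.

\begin{lemma}\label{sup}
Let $(\nu_t)_{0\le t\le T}$ be nonnegative measures on $\R^n$ of the same finite
mass which solve $\partial_t\nu+\dv(V\nu)=0$ with initial value $\nu_0$. Suppose
that $V$ is Borel and $\int_0^T\!\int|V|\,d\nu_tdt<\infty$. Then there is a finite
measure on $C([0,T];\R^n)$, concentrated on absolutely continuous integral curves
of $V$, whose marginal at time $t$ is $\nu_t$ for $t=0$ and for a.e.\ $t$.
\end{lemma}

The next lemma consists of the interior $L^p$ and Schauder estimates for
parabolic systems \cite{Sch,DK}, applied after extending $Z$ by zero to $t<0$.

\begin{lemma}\label{par}
Let $a$ be continuous on $\overline{Q_R}$ with $aG:G\ge c|G|^2$, $c>0$, and let
$a'$ be bounded. Let $Z\in L^\infty_tL^2\cap L^2_tH^1$ solve
\[
Z_t=\dv(a\na Z+f)+a'\na Z+f'\quad\text{in }Q_R,\qquad Z|_{t=0}=0 .
\]
Then for $2\le p<\infty$, $s<s'\le R$ and $t\le T$,
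\begin{equation}\label{lp}
\|\na Z\|_{L^p(B_s\times(0,t))}\le
C\big\||f|+|f'|+(s'-s)^{-1}|Z|\big\|_{L^p(B_{s'}\times(0,t))},
\end{equation}
with $C$ independent of $s,s',t$. If moreover $a$ and $f$ are H\"older
continuous, $f|_{t=0}=0$ and $f'$ is bounded, then $\na Z$ is bounded on $Q_s$.
\end{lemma}

We now fix an exponent $q$. If $N=3$, let $q=6$. If $N=2$, let $q\ge24$ be large.
By \eqref{gam} we then have $H^1\subset L^q$ locally and, with
$\kappa=(\ga+1)/(2\ga)$,
\begin{equation}\label{exp}
q\ge6,\qquad \frac1\ga+\frac2q<\frac23,\qquad \kappa+\frac2q<1,\qquad
\frac{2}{q(\ga-1)}\le\frac16,\qquad N\Big(\kappa-\frac13\Big)<1 .
\end{equation}
Finally, put
\[
h(s)=\frac{s^\ga-1-\ga(s-1)}{\ga-1},\qquad s\ge0 .
\]
This function is comparable to $(s-1)^2$ on bounded sets and to $s^\ga$ for
$s\ge2$. Since $\ga>3/2$, it follows that
\begin{equation}\label{h}
\begin{gathered}
|s-1|\le C(h^{1/2}+h^{2/3}),\qquad |s^\ga-1|\le C(h^{1/2}+h),\qquad s^\ga\le C(1+h),\\
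h(as)\le C\big(h(s)+|a-1|^2\big)\quad\text{for }|a-1|\le1/2 .
\end{gathered}
\end{equation}

\section{A priori estimates (I): decay of the excess}\label{s3}

In this section and the next we fix a suitable weak solution, a time $T$, a
number $M>1$, and a ball $B_*$ whose closure lies in $\Omega_0$. Constants $C$
may depend on $\mu,\lambda,\ga,C_*,T,M$ and on the data in $\overline{B_*}$. They
do not depend on the quantities $r,\ve,\theta$ below, except that $C_\theta$ may
depend on $\theta$. We fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and
$\chi=1$ on $B_{1/2}$.

A \emph{frame} at $y\in B_*$ is a pair $(X,F)\in H^2(0,T)$, where $X(t)$ is a
point and $F(t)$ an invertible matrix, such that
\begin{equation}\label{init}
X(0)=y,\qquad\dot X(0)=u_0(y),\qquad F(0)=I,\qquad\dot F(0)=0 .
\end{equation}
It describes the affine motion with velocity $U$ and density $\bar\rho$, where
\[
A=\dot FF^{-1},\qquad U(x,t)=\dot X+A(x-X),\qquad\bar\rho(t)=\rho_0(y)/\det F .
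\]
It is an \emph{$M$-frame} if $\|A\|_{L^2(0,T)}\le M$. In that case $F$, $F^{-1}$,
$\bar\rho$ and $1/\bar\rho$ are bounded by $C$. The \emph{tube} of radius $r$ is
\[
\Sigma_r=\{(X(t)+rF(t)\eta,\,t):\eta\in B_1,\ 0\le t<T\}.
\]
We call $r\le1$ \emph{admissible} if $B_r(y)\subset B_*$ and
$\overline{\Sigma_r}\subset\Omega\times[0,T]$. For $x=X+rF\eta$ define
\[
\vr(\eta,t)=\frac{\rho(x,t)}{\bar\rho(t)},\qquad
w(\eta,t)=\frac{u(x,t)-U(x,t)}r,\qquad
g(\eta,t)=r\ddot X+r^2\ddot F\eta ,
\]
and $\tilde w=F^{-1}w$. Note that $g=r(U_t+U\cdot\na_xU)$. As $g$ is affine in
$\eta$, all its spatial norms on $B_1$ are equivalent. In the variables
$(\eta,t)$, the system \eqref{ns} reads
\begin{gather}
\vr_t+\dv(\vr\tilde w)=0,\label{c}\\
r^2\big((\vr w)_t+\dv(\vr w\otimes\tilde w)+\vr Aw\big)+\vr g
+\bar\rho^{\,\ga-1}F^{-T}\na(\vr^\ga-1)=\LL w,\label{m}
\end{gather}
where $\LL w=\bar\rho^{-1}\dv\big(\St(\na w\,F^{-1})F^{-T}\big)$. The operator
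$\LL$ is uniformly strongly elliptic, and its coefficients depend only on $t$. By
\eqref{init},
\begin{equation}\label{id}
|\vr(\cdot,0)-1|\le Cr,\qquad|w(\cdot,0)|\le C .
\end{equation}
We write $h=h(\vr)$ and $e=r^2\vr|w|^2+h$, and set
\[
W=\|w\|_{L^2_tH^1(B_1)},\qquad\Gamma=\|g\|_{L^2(Q_1)} .
\]
The \emph{excess} is
\[
\Phi(X,F,r)=\sup_t\int_{B_1}e\,d\eta+W^2+\Gamma^2+r^{-N}\D(\Sigma_r)+r .
\]

\begin{proposition}\label{decay}
There are $\theta,\ve_0\in(0,1/2)$ with the following property. Let $(X,F)$ be an
$M$-frame at $y$, let $r$ be admissible, and suppose that
$\Phi(X,F,r)\le\ve^2\le\ve_0^2$. Then there is a frame $(X',F')$ at $y$, for
which $\theta r$ is admissible, such that
\begin{gather}
\Phi(X',F',\theta r)\le\theta^{1/2}\ve^2,\label{d1}\\
\|A'-A\|_{L^2(0,T)}+\|F'-F\|_{H^1(0,T)}+r^{-1}\|X'-X\|_{H^1(0,T)}\le C\ve .\label{d2}
\end{gather}
\end{proposition}

We prove this at the end of the section, after three lemmas. The first is a
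Caccioppoli inequality. It assumes no smallness, because it will also be used to
start the iteration.

\begin{lemma}\label{cac}
For an $M$-frame and an admissible $r$, put
\[
\E=\sup_t\int\chi^6e\,d\eta,\qquad\HH=\iint_{Q_1}h^{4/3}\,d\eta dt,\qquad
\mathfrak q=r^{-N-1}|\Q|(\Sigma_r).
\]
Suppose that $\sup_t\int_{B_1}\vr\,d\eta\le2|B_1|$. Then, for a.e.\ $t$,
\begin{equation}\label{wt}
\int\chi^6\vr|f|^2d\eta\le C(1+\E)^{1/6}\|f\|_{H^1(B_1)}^2\qquad\text{for all }f\in H^1(B_1),
\end{equation}
and
\begin{equation}\label{ca}
\begin{aligned}
&\E+\iint\chi^6|\na w|^2d\eta dt+r^{-N}\D(\Sigma_{r/2})\\
&\quad\le C\Big(r^2+\|w\|_{L^2(Q_1)}^2+(1+\E)^{1/6}\Gamma^2+r(1+\E)^\kappa W^2
+\E^{1/3}\HH^{1/2}W+\mathfrak q\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Interpolation between $L^1$ and $L^\ga$ gives
$\|\chi^6\vr\|_{L^{q/(q-2)}}\le C(1+\E)^{2/(q(\ga-1))}$. Together with
\eqref{exp}, this proves \eqref{wt}.

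Let $v=u-U$, $\bar P=\bar\rho^{\,\ga}$, and
\[
E_{\rm rel}=\tfrac12\rho|v|^2+H(\rho)-H'(\bar\rho)\rho+\bar P
=\tfrac12\bar\rho\,r^2\vr|w|^2+\bar P\,h(\vr).
\]
Add to \eqref{lei} the momentum equation tested with $-\varphi U$ and the
continuity equation tested with $\varphi(\frac12|U|^2-H'(\bar\rho))$. These test
functions are allowed, since $U$ is smooth in $x$ and $H^1$ in $t$. Using
$\dot{\bar\rho}=-\bar\rho\tr A$ and $\int\St(A):\na(\varphi v)\,dx=0$, we obtain
\[
\begin{aligned}
&\partial_tE_{\rm rel}+\dv\big(E_{\rm rel}\,u+(P-\bar P)v-\St(\na v)^Tv-\Q\big)
+\St(\na v):\na v+\D\\
&\qquad\le-\rho v\cdot(U_t+U\cdot\na U+Av)-(\ga-1)\bar P\,h(\vr)\tr A
\end{aligned}
\]
in the sense of distributions, with the initial value included. Test this with
$\chi(\eta)^6$, which is transported by $U$, times a cutoff in time, and divide by
$r^N$. By \eqref{h} and \eqref{id}, for a.e.\ $t$,
\[
\begin{aligned}
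&\int\chi^6e(t)+\int_0^t\!\!\int\chi^6|\na w|^2+r^{-N}\int_{\Omega\times[0,t)}\chi^6d\D\\
&\quad\le C(r^2+\mathfrak q)+C\int_0^t\!\!\int
\Big(|A|\chi^6e+\chi^6\vr|g||w|+\chi^5|w|\big(e+h^{1/2}+|\na w|\big)\Big).
\end{aligned}
\]
For any $\delta\in(0,1)$,
\[
\chi^5|w|(h^{1/2}+|\na w|)\le\chi^6h+\delta\chi^6|\na w|^2+C\delta^{-1}|w|^2 .
\]
By the Cauchy--Schwarz inequality and \eqref{wt},
\[
\int\chi^6\vr|g||w|\le C\|g\|_{L^\infty(B_1)}(1+\E)^{1/12}\|\chi^3w\|_{H^1}.
\]
The two parts of $\chi^5|w|e$ are estimated by H\"older's inequality, using
\eqref{exp} and $4\ga>6$:
\[
r^2\!\int\chi^5\vr|w|^3\le Cr\,\E^{1/2}\Big(\int\chi^{4\ga}\vr^\ga\Big)^{1/(2\ga)}\|w\|_{L^q}^2
\le Cr(1+\E)^\kappa\|w\|_{H^1}^2,
\]
\[
\int\chi^5h|w|\le\E^{1/3}\Big(\int_{B_1}h^{4/3}\Big)^{1/2}\|w\|_{L^6}.
\]
We absorb the terms containing $\chi^3\na w$ and apply Gronwall's inequality with
the integrable coefficient $C(1+|A|)$. This gives \eqref{ca}.
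\end{proof}

The second lemma controls the pressure where the density is large.

\begin{lemma}\label{pre}
If $\Phi(X,F,r)\le\ve^2\le1$ for an $M$-frame, then
$\iint_{Q_{1/2}}h^{4/3}\,d\eta dt\le C\ve$.
\end{lemma}

\begin{proof}
Let $b$ be smooth and nondecreasing, with $b(s)=0$ for $s\le2$ and
$b(s)=s^{\ga/3}$ for $s\ge3$, and write $b=b(\vr)$. Then
\[
b+\vr b'\le Ch^{1/3},\qquad b^4\le C(\vr^\ga-1)b,\qquad h^{4/3}\le C(h+b^4).
\]
It suffices to bound $K=\iint\chi^4b^4$, which is finite by Definition
\ref{def}(i). Put
\[
\Psi=\chi^3F\,\na\Delta^{-1}(\chi b).
\]
Then $\Psi\in L^4_tW^{1,4}$, and $\Psi$ is bounded by $C$ in $L^\infty_tW^{1,3}$,
hence in $L^\infty_tL^6$. By Lemma \ref{ren},
\[
\Psi_t=A\Psi+\chi^3F\,\na\Delta^{-1}\big(-\dv(\chi b\tilde w)+b\,\tilde w\cdot\na\chi
-\chi(\vr b'-b)\dv\tilde w\big).
\]
Let $1/s=1/3+1/q$. The field $\chi b\tilde w$ is bounded in $L^2_tL^s$. The other
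two terms in the bracket are bounded in $L^2_tL^{6/5}$, and
$W^{1,6/5}(B_1)\subset L^s(B_1)$. Hence $\|\Psi_t\|_{L^2_tL^s}\le C$.

After mollification we may test \eqref{m} with $\Psi$. The pressure contributes
\[
-\iint\bar\rho^{\,\ga-1}(\vr^\ga-1)\big(\chi^4b+\na\chi^3\cdot\na\Delta^{-1}(\chi b)\big).
\]
The first part controls $K$. The second is at most $C\ve K^{1/4}$ in modulus,
because $\|\vr^\ga-1\|_{L^\infty_tL^1}\le C\ve$ and $W^{1,4}\subset L^\infty$.
All other terms, including those at the ends of the time interval, are at most
$C\ve$. Indeed, by \eqref{exp},
\[
\|\na w\|_{L^2_tL^2}+\|\vr g\|_{L^2_tL^{3/2}}+\|\vr w\|_{L^2_tL^{s'}}
+\|\vr|w|^2\|_{L^1_tL^{3/2}}+r\|\vr w\|_{L^\infty_tL^{6/5}}\le C\ve ,
\]
where $s'=s/(s-1)$. Thus $K\le C\ve(1+K^{1/4})$, and so $K\le C\ve$.
\end{proof}

The third lemma shows that $w$ is close to a field which is smooth in $\eta$.

\begin{lemma}\label{lin}
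If $\Phi(X,F,r)\le\ve^2\le1$ for an $M$-frame, there is a vector field $z$ on
$Q_{1/4}$ with $z(\cdot,0)=0$ and
\[
\|z\|_{L^2_tC^2(B_{1/4})}+r^2\|z_t\|_{L^2_tC^2(B_{1/4})}\le C\ve,\qquad
\|w-z\|_{L^2(Q_{1/8})}\le C\ve^{4/3}.
\]
\end{lemma}

\begin{proof}
Define the linear operator
\[
\PP v=r^2v_t-\LL v-\ga\bar\rho^{\,\ga-1}F^{-T}\na\int_0^t\dv(F^{-1}v)\,ds .
\]
We regard $B_1$ as a subset of $(\R/2\pi\mathbb Z)^N$. If $\PP v=f$ on this
torus, then the Fourier coefficient of $v$ at a frequency $k\ne0$ satisfies
\[
\frac{r^2}2\frac d{dt}|\hat v|^2+\frac{|k|^2}C|\hat v|^2
\le|\hat f||\hat v|+C|k|^2|\hat v|\int_0^t|\hat v|\,ds .
\]
Therefore $j(t)=|k|^2\int_0^t|\hat v|^2$ obeys
\[
j(t)\le Cr^2|\hat v(0)|^2+C|k|^{-2}\int_0^T|\hat f|^2+C\int_0^tj .
\]
By Gronwall's inequality, for every real $s$ and uniformly in $r$,
\begin{equation}\label{four}
\|v-\langle v\rangle\|_{L^2_tH^{s+1}}\le C\big(r\|v(0)\|_{H^s}+\|\PP v\|_{L^2_tH^{s-1}}\big),
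\end{equation}
where $\langle v\rangle$ is the spatial mean.

Let $m=\vr w$. By \eqref{c}, $\vr=\vr(\cdot,0)-\int_0^t\dv(F^{-1}m)$. Also
$\vr^\ga-1=\ga(\vr-1)+(\ga-1)h$. So \eqref{m} becomes $\PP m=-g+f$ in $Q_1$, with
\[
f=\LL(w-m)-(\vr-1)g-r^2\dv(\vr w\otimes\tilde w)-r^2Am
-\bar\rho^{\,\ga-1}F^{-T}\na\big((\ga-1)h+\ga(\vr(\cdot,0)-1)\big).
\]
By \eqref{h}, $\|\vr-1\|_{L^\infty_tL^{3/2}}\le C\ve$. Recall also that
$r\le\ve^2$ and $r\|m\|_{L^\infty_tL^1}\le C\ve$. Hence each of the functions
\[
w-m,\quad(\vr-1)g,\quad r^2\vr w\otimes\tilde w,\quad r^2Am,\quad h,\quad\vr(\cdot,0)-1
\]
has norm at most $C\ve^2$ in $L^2_tL^1(B_1)$. Since $L^1\subset H^{-2}$, we get
$\|\chi f\|_{L^2_tH^{-4}}\le C\ve^2$.

Add to $\chi f$ and $\chi m(\cdot,0)$ multiples of a fixed smooth function
supported outside $B_1$, so that they have mean zero. Let $v$ be the mean-zero
solution of the problem for $\PP$ with this right side and this initial value. By
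\eqref{four} and \eqref{id}, $\|v\|_{L^2_tH^{-2}}\le C\ve^2$. The field $z=m-v$
satisfies
\[
\PP z=-g\ \text{ in }Q_{1/2},\qquad z(\cdot,0)=0\ \text{ in }B_{1/2},\qquad
\|\chi z\|_{L^2_tH^{-2}}\le C\ve .
\]
For $\zeta\in C_c^\infty(B_{1/2})$, the commutator $[\PP,\zeta]$ is of first
order in $\eta$ and contains no time derivative. Applying \eqref{four} to
$\zeta z$ therefore gains one derivative. After eight steps with nested cutoffs,
$\|z\|_{L^2_tH^6(B_{1/4})}\le C\ve$. The equation then gives
$r^2\|z_t\|_{L^2_tH^4(B_{1/4})}\le C\ve$, and $H^4\subset C^2$.

Finally, let $\zeta\in C_c^\infty(B_{1/4})$ equal $1$ on $B_{1/8}$. The function
$\zeta(w-z)=\zeta(w-m+v)$ has norm at most $C\ve^2$ in $L^2_tH^{-2}$ and at most
$C\ve$ in $L^2_tH^1$. Interpolation gives the bound $C\ve^{4/3}$ in $L^2_tL^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Throughout, $\theta$ is small and $\ve$ is small in terms of $\theta$. With $z$
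from Lemma \ref{lin}, let $\ell(\eta,t)=z(0,t)+\na z(0,t)\eta$. Since
$\ell(\cdot,0)=0$, we have
\begin{equation}\label{ell}
\|\ell\|_{L^2(Q_1)}+r^2\|\ell_t\|_{L^2(Q_1)}+r\|\ell\|_{L^\infty(Q_1)}\le C\ve .
\end{equation}
The field $U'(x,t)=U(x,t)+r\ell(\eta,t)$ is affine in $x$, with gradient
$A'=A+\na\ell\,F^{-1}$. Define $(X',F')$ by
\[
\dot X'=U'(X',t),\quad X'(0)=y,\qquad\dot F'=A'F',\quad F'(0)=I .
\]
This is a frame at $y$, and \eqref{d2}, with a constant independent of $\theta$,
follows from \eqref{ell} and Gronwall's inequality. In particular it is an
$(M+1)$-frame.

We consider this frame at the radius $r'=2\theta r$, and mark the corresponding
quantities with primes. By \eqref{d2}, the ball $|\eta'|<1$ lies in the region
$|\eta|<3\theta$, so $r'$ is admissible. At corresponding points,
\[
\vr'=\frac{\det F'}{\det F}\,\vr,\qquad w'=\frac{w-\ell}{2\theta},\qquad
g'=2\theta\big(g+r^2\ell_t+r^2A'\ell\big).
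\]
On $B_{3\theta}$ we have $|z-\ell|\le C\theta^2\|z\|_{C^2}$. Thus Lemma \ref{lin}
and \eqref{ell} give
\begin{equation}\label{fine}
\|w'\|_{L^2(Q_1)}^2+\Gamma'^2\le C\theta^2\ve^2+C_\theta\ve^{8/3}.
\end{equation}
From \eqref{h}, \eqref{ell} and Lemma \ref{pre} we get the cruder bounds
\begin{equation}\label{crude}
\sup_t\int_{B_1}e'\,d\eta'+W'^2\le C_\theta\ve^2,\qquad\HH'\le C_\theta\ve .
\end{equation}
In particular $\int_{B_1}\vr'\le2|B_1|$.

To estimate $\mathfrak q'$, note that
\[
\Sigma'_{r'}\subset\TT_{L\theta r}(X'),\qquad\TT_{2L\theta r}(X')\subset\Sigma_r
\]
for a constant $L=L(M,T)$. The set $\{\eta\in B_1:\vr<1/2\}$ has measure at most
$C\ve^2$ for a.e.\ $t$. So \eqref{Q} applies with $\alpha=C_\theta\ve^2$, and it
gives $\mathfrak q'\le C_\theta\ve^{8/3}$.

We insert these bounds in \eqref{ca} for the new frame. Since
$\E'^{1/3}\HH'^{1/2}W'\le C_\theta\ve^{13/6}$ and $r\le\ve^2$, the right side is
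at most $C\theta^2\ve^2+C_\theta\ve^{13/6}$. Restricting to $|\eta'|<1/2$ and
using \eqref{fine} again, we find
\[
\Phi(X',F',\theta r)\le(C\theta^2+\theta)\ve^2+C_\theta\ve^{13/6}.
\]
Choosing first $\theta$ and then $\ve_0$ yields \eqref{d1}.
\end{proof}

\section{A priori estimates (II): higher order regularity}\label{s4}

We first iterate Proposition \ref{decay} to construct the flow map.

\begin{lemma}\label{flow}
There is $\ve_1>0$ with the following property. Let $(X_*,F_*)$ be an
$(M-1)$-frame at $y_0$, let $r$ be admissible, and suppose that
$\Phi(X_*,F_*,r)\le\ve_1^2$. Put $B=B_{r/8}(y_0)$. Then there is a continuous map
$X:B\times[0,T]\to\Omega$ with $X(y,0)=y$ and $|X-X_*|\le Cr$ such that:

{\rm(i)} each $X(\cdot,t)$ is a $C^1$ diffeomorphism onto its image, and $\na X$
and its inverse are bounded and H\"older continuous in $(y,t)$;

{\rm(ii)} $X_t\in L^2(B\times(0,T))$, and almost everywhere
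\begin{equation}\label{lag}
X_t=u(X,t),\qquad\rho(X,t)\det\na X=\rho_0 .
\end{equation}
\end{lemma}

\begin{proof}
For $y\in B$ let $r_0=r/2$, $F_y^0=F_*$ and
\[
X_y^0=X_*+F_*(y-y_0)+r^2(1-e^{-t/r^2})\big(u_0(y)-u_0(y_0)\big).
\]
This is an $(M-1)$-frame at $y$, and its tube of radius $r_0$ lies in the given
tube. We have
$\|\dot F_*\|_{L^\infty}^2\le2\|\dot F_*\|_{L^2}\|\ddot F_*\|_{L^2}\le Cr^{-2}$.
So the last term of $X^0_y$ changes $U$ by $O(r)$ in $L^\infty(0,T)$ and by
$O(r^2)$ in $L^2(0,T)$, and it changes $g$ by $O(r)$ in $L^2(0,T)$. Moreover
$\rho_0(y)/\rho_0(y_0)=1+O(r)$. Hence $\Phi(X_y^0,F_y^0,r_0)\le C_1^2\ve_1^2$ for
a constant $C_1$.

Put $r_k=\theta^kr_0$ and $\delta_k=C_1\ve_1\theta^{k/4}$. If $\ve_1$ is small,
Proposition \ref{decay} gives inductively frames $(X_y^k,F_y^k)$ with
\begin{equation}\label{it}
\Phi(X_y^k,F_y^k,r_k)\le\delta_k^2 .
\end{equation}
They remain $M$-frames because $C\sum\delta_k\le1$. By \eqref{d2} they converge
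to limits $X(y,\cdot)$ and $F(y,\cdot)$, and
\begin{equation}\label{lim}
r_k^{-1}\|X_y^k-X(y,\cdot)\|_{H^1(0,T)}+\|F_y^k-F(y,\cdot)\|_{H^1(0,T)}\le C\delta_k .
\end{equation}

Next we compare neighboring particles. Choose $c_1>0$ so that
$B_{2c_1}\subset F(t)B_1$ for all $M$-frames. Let $|y'-y|\le c_2r_k$, where
$c_2<c_1$ is small. Let $[0,t_1]$ be the maximal interval on which
$|X_{y'}^k-X_y^k|\le c_1r_k$. On this interval both tubes contain the ball
$B_{c_1r_k}(X_y^k(t))$, where the affine fields $U_y^k$ and $U_{y'}^k$ are both
close to $u$ by \eqref{it}. Therefore
\[
\int_0^{t_1}\Big(r_k^{-2}\big|(U_{y'}^k-U_y^k)(X_{y'}^k,t)\big|^2+|A_{y'}^k-A_y^k|^2\Big)dt\le C\delta_k^2 .
\]
The function $\xi=X_{y'}^k-X_y^k-F_y^k(y'-y)$ vanishes at $t=0$ and satisfies
\[
\dot\xi=A_y^k\xi+(U_{y'}^k-U_y^k)(X_{y'}^k,t).
\]
Hence $|\xi|\le Cr_k\delta_k$ on $[0,t_1]$, and likewise
$|F_{y'}^k-F_y^k|\le C\delta_k$. If $c_2$ and $\ve_1$ are small, it follows that
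$|X_{y'}^k-X_y^k|\le c_1r_k/2$ there, so $t_1=T$. Now choose $k$ with
$c_2r_{k+1}<|y'-y|\le c_2r_k$ and use \eqref{lim}. We obtain, for
$|y'-y|\le c_2r_0$,
\[
\frac{|X(y',t)-X(y,t)-F(y,t)(y'-y)|}{|y'-y|}+|F(y',t)-F(y,t)|
\le C\ve_1\Big(\frac{|y'-y|}r\Big)^{1/4}.
\]
Thus $\na X=F$ is H\"older continuous in $y$. It is H\"older continuous in $t$
because $F(y,\cdot)$ is bounded in $H^1(0,T)$. Since $|F-F_*|\le C\ve_1$ on the
convex set $B$, the map $X(\cdot,t)$ is bi-Lipschitz. This proves (i).

Finally, by \eqref{it} and \eqref{lim}, for each $y\in B$,
\[
\int_0^T\!\avg_{B_{c_1r_k}(X(y,t))}\Big(|u-X_t(y,t)|+\Big|\rho-\frac{\rho_0(y)}{\det F(y,t)}\Big|\Big)dxdt
\le C(r_k+\delta_k).
\]
The right side is summable in $k$, so the mean values tend to zero for a.e.\ $t$.
By (i), $X(y,t)$ is a Lebesgue point of $(\rho,u)(\cdot,t)$ for a.e.\ $(y,t)$.
This gives \eqref{lag}.
\end{proof}

\begin{lemma}\label{smooth}
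The map $X$ of Lemma \ref{flow} is $C^\infty$ on $B\times[0,T]$. Consequently
$(X(y,t),t)\in\OO$ for $y\in B$ and $0\le t<T$.
\end{lemma}

\begin{proof}
Let $v=X_t$, $F=\na X$ and $J=\det F$. By Lemma \ref{flow},
\[
v\in L^\infty_tL^2\cap L^2_tH^1,\qquad F=I+\int_0^t\na v\,ds ,
\]
and $\rho$ is bounded on the image of $X$. Given
$\psi\in C_c^\infty(B\times[0,T))$, define $\phi$ by $\phi(X(y,t),t)=\psi(y,t)$.
Then $\na\phi$ is bounded, $\phi_t\in L^2$, and
$(\phi_t+u\cdot\na\phi)(X,t)=\psi_t$. So $\phi$ can be used as a test function in
the momentum equation, and we find
\begin{equation}\label{le}
\rho_0v_t=\dv\Big(J\big[\St(\na v\,F^{-1})-(\rho_0/J)^\ga I\big]F^{-T}\Big),\qquad v|_{t=0}=u_0 .
\end{equation}
After division by $\rho_0$, this has the form
\[
v_t=\dv G_1(y,F,\na v)+G_0(y,F,\na v),
\]
where $G_0,G_1$ are smooth and affine in $\na v$. The coefficient $a(y,F)$ of
$\na v$ in $G_1$ is uniformly elliptic and H\"older continuous. We apply the last
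assertion of Lemma \ref{par} to $Z=v-u_0$, with
$f=G_1(y,F,\na u_0)-G_1(y,I,\na u_0)$. It shows that $\na v$ is bounded on
$B'\times(0,T)$ for every $B'\Subset B$.

We claim that $\na^kv\in L^p(B'\times(0,T))$ for all $k\ge1$, $p<\infty$ and
$B'\Subset B$. Assume this up to some $k\ge1$. Then the derivatives of $F$ up to
order $k-1$ have the same integrability. Let $Z$ be a spatial difference quotient
of a spatial derivative of order $k-1$ of $v-u_0$. On a ball $B'\Subset B$, which
we translate to $B_R$, it satisfies $Z|_{t=0}=0$ and
\[
Z_t=\dv\Big(a\na Z+b\int_0^t\na Z+f\Big)+a'\na Z+b'\int_0^t\na Z+f' .
\]
Uniformly in the step of the difference quotient, $a$ is elliptic and H\"older
continuous, and $a',b,b'$ are bounded, because $\na v$ is bounded. The functions
$Z,f,f'$ are bounded in every $L^p$, because they are estimated by products of
derivatives covered by the induction hypothesis. Put
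\[
\Theta(t)=\sup_{s<R}\,(R-s)\|\na Z\|_{L^p(B_s\times(0,t))},
\]
which is finite for each fixed step. Estimate \eqref{lp} with $s'=(R+s)/2$ gives
\[
\Theta(t)^p\le C'+C'\int_0^t\Theta(\tau)^p\,d\tau ,
\]
with $C'$ independent of the step. Gronwall's inequality proves the claim for
$k+1$.

Thus $v$ and $F$ have spatial derivatives of all orders in every $L^p$, locally
in $B$. Time derivatives are obtained successively from \eqref{le} and
$F_t=\na v$. Hence $X$ is smooth, and the last assertion follows from
\eqref{lag}.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}\label{s5}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $y_0=Y(0)$, and let $r_k$ be the sequence in the statement. Define $F_0$ by
$\dot F_0=A_0F_0$, $F_0(0)=I$, and put $L=\sup_t(|F_0|+|F_0^{-1}|)$. We shall
construct frames at $y_0$ whose excess tends to zero. The pair $(Y,F_0)$ cannot
serve, since it is only $H^1$ in time. Below, $o(1)$ refers to $k\to\infty$.

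\emph{Step 1. The density is close to $\rho_Y$ uniformly in time.} Define
$\vr,w$ from $(Y,F_0)$ as in Section \ref{s3}, with radius $r_k/(2L)$ and
$\eta\in B_2$. Equation \eqref{c} still holds. By \eqref{leb}, $\vr$ is bounded
in $L^2(Q_2)$ and $w\to0$ in $L^2_tH^1(B_2)$. Lemma \ref{ren} with
$b(s)=(s-1)^2/(s+1)$ gives
\[
\sup_t\int_{B_1}b(\vr)\le o(1)+C\iint_{Q_2}(1+\vr)(|w|+|\na w|)=o(1).
\]
Therefore, with $s_k=r_k/(2L^2)$,
\begin{equation}\label{unif}
\sup_t\avg_{B_{s_k}(Y(t))}|\rho-\rho_Y|\,dx\to0,\qquad s_k^{-N-1}|\Q|(\TT_{s_k}(Y))\to0 .
\end{equation}
The second limit follows from the first, from \eqref{Q}, and from the assumption
on $\D$.

\emph{Step 2. Smoothing on the viscous time scale.} Let $r=s_k/(2L)$. Define a
frame $(X,F)$ at $y_0$ by \eqref{init} and
\[
r^2\ddot X+\dot X=\dot Y,\qquad r^2\ddot F+\dot F=\dot F_0 .
\]
The kernel $K_r(t)=r^{-2}e^{-t/r^2}$, $t>0$, is an approximate identity with
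$\|K_r\|_{L^1}=1$ and $\|K_r\|_{L^2}\le1/r$. Hence $\dot X\to\dot Y$ and
$\dot F\to\dot F_0$ in $L^2(0,T)$. Approximating $\dot Y$ by bounded functions,
we also see that $r\|\dot X\|_{L^\infty}\to0$. So, uniformly in $t$,
\[
F\to F_0,\qquad Y-X=r^2(\dot X-u_0(y_0))=o(r).
\]
Let $M=\|A_0\|_{L^2}+2$. For large $k$, $(X,F)$ is an $(M-1)$-frame, $r$ is
admissible, and $\Sigma_r\subset\TT_{s_k}(Y)$.

From now on, the notation of Section \ref{s3} refers to this frame. We have
\[
g=\frac{\dot Y-\dot X}r+(\dot F_0-\dot F)\eta,\qquad
w_0:=w-g=\frac{u-\dot Y-r\dot F_0\eta}{r}.
\]
Since $A_0(x-Y)/r=\dot F_0\eta+o(1)|A_0|$, it follows from \eqref{leb} and
\eqref{unif} that
\begin{equation}\label{small}
\|w_0\|_{L^2_tH^1(B_1)}+\|\na g\|_{L^2(0,T)}+r\Gamma+\HH+\mathfrak q
+\sup_t\|\vr-1\|_{L^1(B_1)}=o(1).
\end{equation}
In particular, Lemma \ref{cac} applies. The global energy bound and the estimate
$|U|\le C/r$ in the tube give
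\begin{equation}\label{apr}
\E\le Cr^{-N}.
\end{equation}

\emph{Step 3. The acceleration.} Take $0\le\zeta\in C_c^\infty(B_{1/2})$ with
$\int\zeta=1$, and put $p(t)=\int\vr w\zeta\,d\eta$. Then
\begin{equation}\label{pg}
\int\vr g\zeta=p-\int\vr w_0\zeta .
\end{equation}
Testing \eqref{m} with $\zeta$ gives $r^2\dot p+p=f_1+r^2f_2$, where
\[
f_1=\int\vr w_0\zeta+\bar\rho^{\,\ga-1}\!\int(\vr^\ga-1)F^{-T}\na\zeta+\langle\LL w,\zeta\rangle,
\qquad f_2=-Ap+\int\vr w\,(\tilde w\cdot\na\zeta).
\]
We have $\int_{B_{1/2}}h\le C\E^{1/3}(\int_{B_1}h^{4/3})^{1/2}$. Combining this
with \eqref{h}, \eqref{wt} and \eqref{small}, we get
\[
\|f_1\|_{L^2(0,T)}=o(1)(1+\E)^{1/3},\qquad
\|f_2\|_{L^1(0,T)}\le C\big(\|p\|_{L^2}+\Gamma^2+(1+\E)^{1/6}\big).
\]
By the bounds on $K_r$,
\[
\|p\|_{L^2}\le Cr+\|f_1\|_{L^2}+r\|f_2\|_{L^1}.
\]
Since $\int\vr\zeta\to1$ uniformly in $t$, \eqref{pg} shows that
$\Gamma\le C\|p\|_{L^2}+o(1)(1+\E)^{1/12}$. Altogether,
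\[
\Gamma\le Cr\Gamma^2+o(1)(1+\E)^{1/3}.
\]
As $r\Gamma\to0$ and $w=w_0+g$, we conclude that
\begin{equation}\label{GW}
\Gamma+W=o(1)(1+\E)^{1/3}.
\end{equation}

\emph{Step 4. Conclusion.} By \eqref{apr} and the last inequality in
\eqref{exp}, $r(1+\E)^{\kappa-1/3}$ is bounded. So \eqref{small} and \eqref{GW}
show that the right side of \eqref{ca} is $o(1)(1+\E)$. Hence $\E\to0$. Then
\eqref{GW} and \eqref{ca} give $\Phi(X,F,r/2)\to0$.

For large $k$, Lemmas \ref{flow} and \ref{smooth} provide an integral curve of
$u$ which starts at $y_0$, has its graph in $\OO$ for $t<T$, and stays within
$Cr$ of $Y$. Since $u$ is smooth in $\OO$, this curve does not depend on $k$.
Therefore it is $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, parts (a) and (b)]
Fix $T$ and Borel representatives of $\rho$, $u$ and $\na u$. Let $\nu_t$ be the
image of $\rho(x,t)\,dx$ under $x\mapsto(x,z)$, $z=\log\rho(x,t)$. We use Lemma
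\ref{ren} with $b(\rho)=\rho\,\zeta(\log\rho)$, $\zeta\in C_c^\infty(\R)$. It says
that $\nu_t$ solves the continuity equation in the variables $(x,z)$ with
velocity $(u,-\dv u)$.

Since $4\ga/3>2$, this velocity is integrable against $\nu_t\,dt$ unless
$\Omega=\R^N$. In that case it becomes integrable in the coordinates
$(x,\omega(x)z)$, where $\omega>0$ is smooth and decays so fast that
\[
\iint\rho\big(\omega|\na u|+|\na\omega||u||\log\rho|\big)\,dxdt<\infty .
\]
Lemma \ref{sup}, which also holds with $x$ on the torus, now gives a finite
measure $\mathbf m$ on absolutely continuous curves $(Y,Z)$. The law of $Y(t)$ is
$\rho(\cdot,t)\,dx$. For $\mathbf m$-a.e.\ curve, $Z(0)=\log\rho_0(Y(0))$, and for
a.e.\ $t$
\[
\dot Y=u(Y,t),\qquad\dot Z=-\dv u(Y,t),\qquad Z=\log\rho(Y,t).
\]
Put $A_0(t)=\na u(Y(t),t)$. Then $\rho(Y(t),t)=\rho_Y(t)$ for a.e.\ $t$.

Let $\mathbf m_K$ be the restriction of $\mathbf m$ to the curves with
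$|Y|\le K$ and $e^Z\le K$ on $[0,T]$. These measures increase to $\mathbf m$.
Under $\mathbf m_K$, the law of $Y(t)$ is at most $K\,dx$. This holds for a.e.\
$t$, and hence for every $t$ by the continuity of the curves. Thus
\begin{equation}\label{comp}
\iint_0^Tf(Y(t),t)\,dt\,d\mathbf m_K\le K\iint_{Q_K}f\,dxdt\qquad\text{for Borel }f\ge0 .
\end{equation}
Taking $f=|u|^2+|\na u|^2$ shows that $\dot Y,A_0\in L^2(0,T)$ for a.e.\ curve.
In a bounded domain we also take $f=|u|/\operatorname{dist}(x,\partial\Omega)$,
which is integrable by Hardy's inequality. It follows that a.e.\ curve stays in
$\Omega$.

Let $f_r(x,t)$ be the mean value over $\xi\in B_r$ of
\[
|\na u(x+\xi)-\na u(x)|^2+\frac{|u(x+\xi)-u(x)-\na u(x)\xi|^2}{r^2}+|\rho(x+\xi)-\rho(x)|^{4\ga/3}.
\]
By the continuity of translations, $f_r\to0$ in $L^1(Q_K)$ for every $K$. Choose
$r_k\to0$ so that $\sum_kf_{r_k}\in L^1(Q_K)$ for every $K$. By \eqref{comp},
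\eqref{leb} holds along $r_k$ for $\mathbf m$-a.e.\ curve. By Fubini's theorem,
\[
\int r^{-N}\D(\TT_r(Y))\,d\mathbf m_K\le K|B_1|\,\D(\Omega\times[0,T]).
\]
So Fatou's lemma gives $\liminf_kr_k^{-N}\D(\TT_{r_k}(Y))<\infty$ for a.e.\
curve. Hence Theorem \ref{th2} applies to $\mathbf m$-a.e.\ curve starting in
$\Omega_0$.

Let $R_T$ be the set of $y\in\Omega_0$ from which there is an integral curve of
$u$ on $[0,T]$ with graph in $\OO$, and let $S_T=\Omega_0\setminus R_T$. Since
$(\rho,u)$ is smooth in $\OO$, the set $R_T$ is open and the flow on it has the
properties stated in (a). The argument above, with $T+1$ in place of $T$, shows
that $\int_{S_T}\rho_0=0$. This proves (a). Under the assumption of (b), for
$t\le T$,
\[
\int_{\OO_t}\rho\,dx\ge\int_{X(R_T,t)}\rho\,dx=\int_\Omega\rho_0\,dy .
\]
The total mass is conserved, so \eqref{mass} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, existence]
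We follow the standard construction and keep track of the local energy.

\emph{Step 1. Approximate solutions.} Suppose first that $\Omega\ne\R^N$. Take
$\beta>\max\{4,\ga\}$ large and $k>\beta+1$. With
$P_\delta=\rho^\ga+\delta\rho^\beta$ and parameters $\sigma,\nu,\delta\in(0,1)$,
consider
\begin{equation}\label{app}
\begin{cases}
\rho_t+\dv(\rho u)=\nu\Delta\rho,\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P_\delta+\nu\na u\na\rho
+\delta|u|^{k-2}u+\sigma(-\Delta)^3u=\dv\St(\na u).
\end{cases}
\end{equation}
In a bounded domain we require $\partial_n\rho=0$ and $u\in H_0^3$. Let
$H_\delta=H+\delta\rho^\beta/(\beta-1)$ and
$E_\delta=\frac12\rho|u|^2+H_\delta$. The data are smoothed as in \cite{FNP},
with positive density, in such a way that the initial density, momentum and
energy density converge in $L^1$ as $\delta\to0$.

Without the last two terms on its left side, \eqref{app} is the system of
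\cite{FNP}. It is solved by the same Galerkin method. For fixed parameters, the
energy estimate bounds $u$ in $L^2_tH^3$. So $\rho$ is bounded above and below,
and $\rho\in L^2_tH^2$, $\rho_t\in L^2_tL^2$. Testing with $u_t$ then gives
$u\in L^\infty_tH^3$ and $u_t\in L^2_tL^2$. We may therefore test with
$\varphi u$, and we obtain
\begin{equation}\label{ale}
\iint\St(\na u):\na(\varphi u)\le\int(E_\delta\varphi)(\cdot,0)
+\iint\big(E_\delta\varphi_t+(E_\delta+P_\delta)u\cdot\na\varphi\big)+\mathcal R
\end{equation}
for $0\le\varphi\in C_c^\infty(\Omega\times[0,\infty))$, where
\[
\mathcal R=\nu\iint\Big(H_\delta\Delta\varphi-\frac\rho2\dv(|u|^2\na\varphi)\Big)
+C\sigma\|u\|_{L^2_tH^3}\|u\|_{L^2_tH^2}.
\]
The energy bounds and interpolation give
$|\mathcal R|\le C(\delta,\varphi)(\nu+\sigma^{1/4})$.

\emph{Step 2. The limits.} We let $\sigma$, $\nu$ and $\delta$ tend to zero, in
this order. For $\Omega=\R^N$ we do so in balls, whose radii then tend to
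infinity. In that case $|\frac d{dt}\int\rho\,\chi(x/R)\,dx|\le C/R$ for $R\ge1$.
So a fixed amount of mass stays in a fixed ball up to time $T$, and Poincar\'e's
inequality bounds $u$ in $L^2_tH^1_{\rm loc}$.

We use the Lions--Feireisl compactness theory; see \cite[Sections 2--4]{FNP},
\cite[Chapters 6--7]{F}, \cite[Chapter 7]{NS}, and, for the whole space,
\cite[Chapters 5 and 7]{L}. It gives the following in each limit, along a
subsequence:
\[
u_n\rightharpoonup u\ \text{ in }L^2_tH^1_{\rm loc},\qquad
\rho_n\to\rho\ \text{ in }L^1_{\rm loc},\qquad
\rho_nu_n\otimes u_n\to\rho u\otimes u\ \text{ in distributions}.
\]
The limit solves the limiting system and satisfies its global energy inequality.
In the first two limits $\rho_n$ is bounded in $L^{\beta+1}$ in space-time, and
once $\nu=0$ the limit satisfies $\rho\in C([0,T];L^1)$.

Our two additional terms do not affect these arguments. The term
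$\sigma(-\Delta)^3u$ tends to zero in $L^2_tH^{-3}$, and the limit $\sigma\to0$
is otherwise the Galerkin limit of \cite{FNP}. The term $\delta|u|^{k-2}u$, and
later its weak limit, is a force of size $O(\delta^{1/k})$ in $L^{k/(k-1)}$. The
test functions in the standard pressure estimates are bounded, and those in the
effective viscous flux identity converge uniformly, so this force passes through
both.

In the last limits we need a stronger pressure bound. Choose $\vartheta>1/3$ so
close to $1/3$ that $\vartheta<1/2$, $1/\ga+2/q+\vartheta\le1$ and
$W^{1,1/\vartheta}\subset L^k\cap L^6$. When $\sigma=\nu=0$, test the momentum
equation with the Bogovskii operator applied to $P_\delta^\vartheta$ minus its
mean, first truncating $P_\delta^\vartheta$. Since $P_\delta^\vartheta$ is
bounded in $L^\infty_tL^{1/\vartheta}$ and $\rho P_\delta'\le\beta P_\delta$, the
H\"older estimates of Lemma \ref{pre} apply with $\vartheta$ in place of $1/3$.
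They give
\[
\iint P_\delta^{1+\vartheta}\le C .
\]
For the expanding balls, the test function
$\zeta^{1/\vartheta}\na\Delta^{-1}(\zeta P^\vartheta)$, with a cutoff $\zeta$,
gives the same bound on compact sets, again as in Lemma \ref{pre}. Thus the final
limit satisfies \eqref{gei} and Definition \ref{def}(i), (ii).

We check that the energy density and the flux $(E_\delta+P_\delta)u$ converge
strongly in $L^1_{\rm loc}$ in each limit. The convergences above imply that
$\sqrt{\rho_n}u_n\to\sqrt\rho\,u$ in $L^2_{\rm loc}$. So $u_n\to u$ locally in
measure on $\{\rho>0\}$, and the quantities in question converge locally in
measure. They are also equi-integrable. For $\rho|u|^3$, write it as
\[
(\sqrt\rho|u|)^{1+s}\rho^{(1-s)/2}|u|^{2-s}
\]
with small $s>0$, and use $\kappa+2/q<1$. For $P_\delta u$, use $u\in L^k$ and
$P_\delta\in L^{1+1/\beta}$ in the first two limits. In the others, use that
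$P_\delta$ is bounded in $L^\infty_tL^1$ and in $L^{1+\vartheta}$, hence in
$L^{p_1}_tL^{p_2}$ for some $p_1>2$ and $p_2>6/5$.

\emph{Step 3. The measures $\D$ and $\Q$.} By a diagonal argument, we find
solutions $(\rho_n,u_n)$ of \eqref{app} which converge to the final limit
$(\rho,u)$ in all the senses above, and for which $\mathcal R\to0$. Put
$v_n=u_n-u$. Along a subsequence, let $\D$ and $\Q$ be the limits, as measures on
$\Omega\times[0,\infty)$, of $\St(\na v_n):\na v_n$ and $\St(\na v_n)^Tv_n$. The
terms of \eqref{ale} which are linear in $v_n$ tend to zero, and we obtain
\eqref{lei}.

It remains to prove \eqref{Q}. We first note that $\rho_n\to\rho$ in
$C([0,T];L^1_{\rm loc})$. Indeed, $b(\rho)=e^{-\rho}$ is convex, so the first
equation of \eqref{app} gives
\[
\int\zeta b(\rho_n(t))\le\int\zeta b(\rho_n(s))+C_\zeta(t-s)^{1/2},
\qquad s<t\le T,\quad0\le\zeta\in C_c^\infty(\Omega).
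\]
We have $\rho_n(s)\to\rho(s)$ for $s=0$ and, along a subsequence, for a.e.\ $s$.
Hence $\limsup\int\zeta b(\rho_n(t_n))\le\int\zeta b(\rho(t))$ whenever
$t_n\to t$. Since $\rho_n(t_n)\rightharpoonup\rho(t)$, strict convexity gives
strong convergence.

Now let $Y,r,\alpha,c$ be as in Definition \ref{def}(iv), and let
$\alpha<\alpha'<3/4$. For large $n$ and all $t\le T$, the set $\{\rho_n<c/2\}$
occupies at most the fraction $\alpha'$ of $B_r(Y(t))$. By the H\"older and
Sobolev--Poincar\'e inequalities,
\[
\int_{B_r(Y(t))}|v_n|^2\le Cr^2\alpha'^{2/3}\int_{B_r(Y(t))}|\na v_n|^2
+C\int_{B_r(Y(t))\cap\{\rho_n\ge c/2\}}|v_n|^2 .
\]
The time integral of the last term tends to zero, because its integrand tends to
zero in measure and is dominated by $4c^{-1}\rho_n|u_n|^2+2|u|^2$. For $T'<T$,
the Cauchy--Schwarz inequality therefore gives
\[
|\Q|\big(\TT_r(Y)\cap\{t<T'\}\big)\le Cr\alpha'^{1/3}\,\D(\TT_{2r}(Y)).
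\]
Letting $T'\uparrow T$ and $\alpha'\downarrow\alpha$, we obtain \eqref{Q}. The
proof of Theorem \ref{th1} is complete.
\end{proof}

\end{document}
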